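\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{a4wide}
\usepackage[utf8]{inputenc}
\usepackage[hyperfootnotes=false]{hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\com}{\operatorname{com}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\lie}{\mathfrak{t}}
\newcommand{\Num}{\mathcal{N}}

\newtheorem{theorem}{Theorem}
\newtheorem{algorithm}[theorem]{Algorithm}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{theorem}{section}

\title{Computing the endomorphism algebra of a simple Jacobian in polynomial time}
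\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic algorithm that computes $\End_K(J)\otimes\Q$ up to isomorphism when $J$ is a simple Jacobian over a number field $K$. It runs in time polynomial in the size of the input, with no restriction on the genus or on the field, and it depends on no conjecture. For an arbitrary Jacobian we compute the ring $\End_K(J)$, in polynomial time whenever the simple factors of $J$ are of $\operatorname{GL}_k$-type with $k$ bounded. Both results rest on a lower bound for simultaneous linear forms in the periods of an abelian variety. When the number of forms is proportional to the dimension, this bound depends polynomially on the dimension.
\end{abstract}

\section{Introduction}

Let $X$ be a smooth projective geometrically connected curve of genus $g\geq 1$ over a number field $K$, and let $J$ be its Jacobian. Lombardo \cite{Lom} gave a practical method to determine the endomorphisms of $J$ when $g=2$, together with a terminating but very slow procedure valid in every dimension. In higher genus one usually approximates the period matrix of $X$ and looks for integer matrices that appear to be endomorphisms. The difficulty is to prove something about the outcome. The known certificates are explicit correspondences on $X$, whose size is not known to be polynomial in $g$. In this paper we show that a polynomial number of digits of the periods already determines the endomorphism algebra of a simple Jacobian.

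Our input is the following. The field $K=\Q(\theta)$ is given by the minimal polynomial of an algebraic integer $\theta$. The curve is given by a possibly singular plane model $F(x,y)=0$, with $F\in\Z[\theta][x,y]$ monic in $y$, and by polynomials $P_1,\ldots,P_g\in\Z[\theta][x,y]$ such that the forms $\omega_i=P_i\,dx/F_y$ are a basis of the regular differentials. For hyperelliptic curves and for smooth plane curves one can take the $P_i$ to be monomials. We denote by $s\geq 2$ the number of bits in the dense representation of these data. Endomorphisms, subvarieties and isogenies are always defined over $K$, and $\End^0=\End_K\otimes\Q$.

\begin{theorem}\label{thm:algebra}
There is a deterministic algorithm that, given $X$, computes in time $s^{O(1)}$ a list of at most $2g$ simple $\Q$-algebras with the following properties.
\begin{enumerate}
\item If $J$ is simple, or isogenous to a power of a simple abelian variety, the first algebra in the list is isomorphic to $\End^0(J)$.
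\item In general, let $J_1,\ldots,J_l$ be the distinct simple isogeny factors of $J$. Then $l$ distinct entries of the list are matrix algebras over $\End^0(J_1),\ldots,\End^0(J_l)$ respectively.
\end{enumerate}
\end{theorem}

Let $k(J)$ be the least integer $k$ such that every $\End^0(J_i)$ contains a number field of degree at least $2\dim J_i/k$.

\begin{theorem}\label{thm:ring}
There is a deterministic algorithm that, given any $X$, computes the ring $\End_K(J)$, with its action on $H_1(X(\CC),\Z)$ and on the tangent space of $J$, in time $s^{O(k(J))}$.
\end{theorem}

The second algorithm does not need to be told $k(J)$. It runs in polynomial time, in any genus, for products of abelian varieties of $\operatorname{GL}_2$-type, such as modular Jacobians and completely split Jacobians. We do not obtain a polynomial-time algorithm for the endomorphism ring of every Jacobian, nor a polynomial-time test for simplicity; remark \ref{rmk:limits} explains what is missing.

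The paper is organised as follows. Section \ref{sect:prelim} collects some standard tools. In section \ref{sect:forms} we bound from below the distance $\delta$ between a period of an $n$-dimensional abelian variety and an algebraic subspace of codimension $c$ of its tangent space. The bound (corollary \ref{cor:forms}) has the shape $\log(1/\delta)\leq U^{O(n/c)}$, where $U$ is polynomial in all the parameters, $n$ included. In section \ref{sect:size} we estimate the size of the objects attached to $X$. In section \ref{sect:algo} we use lattice reduction to construct a semisimple algebra $\Num\supseteq\End^0(J)$ of numerical endomorphisms. We cannot show in general that its elements are true endomorphisms. However, the bound of section \ref{sect:forms} forces the commutants of $\Num$ and of $\End^0(J)$ to have nearly the same dimension, and this is enough to recover $\End^0(J)$ from $\Num$.

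We close this introduction with some comments on earlier work. The numerical approach goes back to van Wamelen \cite{vW}; see \cite{BSZ} for general curves. Costa, Mascot, Sijsling and Voight \cite{CMSV} certify its output by constructing correspondences. They also obtain upper bounds from Frobenius polynomials, which are eventually sharp under the Mumford--Tate conjecture \cite{CMSV,CLV}. Another terminating algorithm is part of \cite{SOW}. To our knowledge, none of these comes with a running time polynomial in the genus. The idea of replacing exact certificates by a separation bound was used for quartic surfaces in \cite{LS}.

On the Diophantine side, the closest results are the estimates for linear forms of Philippon--Waldschmidt \cite{PW} and Gaudron \cite{Gau}, and the period theorem of Masser--W\"ustholz \cite{MW1} in the versions of Bost \cite{Bost} and Gaudron--R\'emond \cite{GR}. Where the constants are explicit they grow at least exponentially with the dimension; for instance, \cite{GR} has $50n^{2n+6}$. Our argument follows Bost's slope method, written here with determinants, and as in \cite{GR} we let the degree of the auxiliary sections tend to infinity. The differentiation argument comes from \cite{ELN,Nak}. The exponential loss is avoided by passing to a well-chosen quotient (proposition \ref{prop:zero}) and by controlling half of the rows of the determinant with a single section, as in the theory of Okounkov bodies.

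\section{Preliminaries}\label{sect:prelim}

\subsection{Notation}

We write $d=[K:\Q]$ and fix an embedding $K\subset\CC$. The constants $C_0,C_1,\ldots$ and those implied by $O(\cdot)$ are absolute and effective.

For an abelian variety $A/K$ of dimension $n$ we denote by $\lie_A$ its tangent space and by $\Lambda_A\subset\lie_A\otimes_K\CC$ its period lattice. A \emph{$\Q$-polarization} $L$ is a positive rational multiple of a polarization. At each complex embedding of $K$ its Riemann form defines a Hermitian norm $\|\cdot\|$ on the tangent space. We set
\[
\chi(A)=(L^n)/n!,\qquad \mu(A)=\chi(A)^{1/n},
\]
so that $\chi(A)$ is the covolume of $\Lambda_A$. Subvarieties carry the induced $\Q$-polarization.

\begin{definition}
A vector of $\lie_A$ is \emph{integral} if it lies in the Lie algebra of the N\'eron model of $A$ over some finite extension of $K$, hence over all larger ones. For $h\geq 1$, an \emph{$h$-basis} is a basis of $\lie_A$ consisting of integral vectors of norm at most $e^h$ at every complex embedding.
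\end{definition}

Homomorphisms preserve integral vectors. Suppose that $L$ is a polarization and that $B\subseteq A$ is an abelian subvariety, and let $e_B\in\End^0(A)$ be the orthogonal projector onto $B$. Then $\chi(B)e_B$ is a homomorphism $A\to B$ \cite[\S 5.3]{BL}. Therefore
\begin{equation}\label{eq:proj}
v\in\lie_A\text{ integral}\ \Longrightarrow\ \chi(B)\,e_Bv\in\lie_B\text{ integral}.
\end{equation}

For a period $\lambda$ of an abelian variety, $A_\lambda$ denotes the smallest abelian subvariety (over $K$) whose complex tangent space contains $\lambda$. The link with endomorphisms is the following; compare \cite{MW2}.

\begin{lemma}\label{lemma:minimal}
Let $B$ be an abelian variety, $V=\Lambda_B\otimes\Q$ and $E=\End^0(B)$. Let $\gamma_1,\ldots,\gamma_m\in\Lambda_B$ be a basis of $V$, and use it to identify $\lie_B^m$ with $\Hom(V,\lie_B)$ and $V^m$ with $\End(V)$. For the period $\lambda=(\gamma_1,\ldots,\gamma_m)$ of $B^m$, the variety $A_\lambda$ has tangent space $\Hom_E(V,\lie_B)$ and rational homology $\End_E(V)$.
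\end{lemma}
\begin{proof}
By Poincar\'e reducibility, $A_\lambda$ is the identity component of the common kernel of the homomorphisms $(a_i):B^m\to B$ such that $\sum a_i\gamma_i=0$. A linear map $\phi$ on $V$ satisfies $\sum a_i\phi(\gamma_i)=0$ for all these $(a_i)$ if and only if it is $E$-linear.
\end{proof}

\subsection{Weighted orders of vanishing}

Let $W\subseteq\lie_A$ be a subspace of codimension $c\geq 0$ and let $R\geq 2$ be an integer. Linear coordinates $z_1,\ldots,z_n$ on the tangent space are \emph{adapted} if $W$ is defined by the vanishing of the last $c$ of them. We give weight $R$ to these $c$ coordinates and weight $1$ to the others. The dual derivations $\partial_i$ receive the same weights.

For a section $\sigma$ of a line bundle and a point $P$, let $\nu_P(\sigma)$ be the least weight of a monomial in the expansion of $\sigma(P+\exp z)$ in a local trivialization. We use the same notation for effective divisors. The \emph{leading form} of $\sigma$ is the part of lowest weight of the expansion at $0$. Once the fibre at $0$ is trivialized, it is a well-defined element of $\operatorname{Sym}(W^\vee)\otimes\operatorname{Sym}((\lie_A/W)^\vee)$.

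If $q:A\to A'$ is surjective, we equip $A'$ with the subspace $q(W)$ and the same $R$. Adapted coordinates on $\lie_{A'}$ pull back to part of an adapted system on $\lie_A$, so orders and leading forms are compatible with $q^*$.

\subsection{Canonical metrics}

Let $\mathcal{M}$ be a symmetric line bundle on $A$, rigidified at the origin. At every place it has a canonical metric, for which $[2]^*\mathcal{M}\cong\mathcal{M}^4$ is an isometry. These metrics are compatible with pullback by homomorphisms.

\begin{lemma}\label{lemma:metrics}
\begin{enumerate}
\item If $\mathcal{M}$ is ample, then $H^0(A,\mathcal{M}^D)$ has a basis whose sup norms are at most $1$ at all finite places and at most $e^{o(D)}$ at the infinite places, as $D\to\infty$.
\item At a finite place of any finite extension of $K$, the bundle $\mathcal{M}$ has a trivialization of constant norm $1$ on the formal group of the N\'eron model, extending the rigidification.
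\end{enumerate}
\end{lemma}
\begin{proof}
(1) The endomorphism $f=[2]^*$ of the ring $\bigoplus_DH^0(A,\mathcal{M}^D)$ multiplies degrees by $4$ and preserves sup norms. Since $[2]$ is finite, this ring is a finitely generated module over the image of $f$. Choose homogeneous generators $u_i$, scaled to have norm at most $1$ at all finite places. By induction, the part of degree $D$ is spanned by products $u_{i_0}f(u_{i_1})f^2(u_{i_2})\cdots$ with $O(\log 2D)$ factors.

(2) Extend $\mathcal{M}$ and its rigidification to the identity component $\mathcal{A}^0$ of the local N\'eron model. The special fibre is irreducible, so the rigidified isomorphism $[2]^*\mathcal{M}\cong\mathcal{M}^4$ also extends. On the integral points of $\mathcal{A}^0$ over the algebraic closure, the logarithm $\phi$ of the ratio of the model metric to the canonical one is bounded and satisfies $\phi(2P)=4\phi(P)$. Hence $\phi=0$.
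\end{proof}

\subsection{An interpolation lemma}

We write $|f|_\rho$ for the maximum of $|f|$ on the disc of radius $\rho$ centred at $0$.

\begin{lemma}\label{lemma:hermite}
Let $f$ be an entire function and let $S,T$ be positive integers. If $|f^{(i)}(k)|/i!\leq\epsilon$ for all integers $1\leq k\leq S$ and $0\leq i<T$, then
\[
|f|_{2S}\leq 2\cdot 3^{-ST}|f|_{12S}+e^{O(ST)}\epsilon .
\]
\end{lemma}
\begin{proof}
Let $P(u)=\prod_k(u-k)^T$ and let $f_k$ be the Taylor polynomial of $f$ of degree $T-1$ at $k$. For $|u|=2S$ the residue theorem gives
\[
\frac{f(u)}{P(u)}=\frac1{2\pi i}\int_{|\zeta|=12S}\frac{f(\zeta)\,d\zeta}{P(\zeta)(\zeta-u)}-\sum_{k}\frac1{2\pi i}\int_{|\zeta-k|=1/2}\frac{f_k(\zeta)\,d\zeta}{P(\zeta)(\zeta-u)} .
\]
Now $|P(u)|\leq(3S)^{ST}$, while $|P|\geq(11S)^{ST}$ on the large circle and $|P|\geq(4^{-S}(S-1)!)^T$ on the small ones.
\end{proof}

\section{A lower bound for linear forms in periods}\label{sect:forms}

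Throughout this section, until corollary \ref{cor:period}, we fix the following data:
\begin{itemize}
\item an abelian variety $A/K$ of dimension $n\geq 1$ with a $\Q$-polarization $L$;
\item a period $\lambda\in\Lambda_A$ with $\|\lambda\|\leq 1$ and $A_\lambda=A$;
\item an $h$-basis $\partial_1,\ldots,\partial_n$, and the subspace $W$ spanned by $\partial_1,\ldots,\partial_{n-c}$.
\end{itemize}
We write $\delta=\dist(\lambda,W\otimes\CC)$.

\begin{theorem}\label{thm:forms}
Let $R\geq 2$ be an integer and let $\Xi=2dn(h+\log R)$. If $\delta\leq\exp(-R\,\Xi^{C_0})$, then $\mu(A)R^{c/n}\leq\Xi^{C_0}$.
\end{theorem}

\subsection{A zero estimate}

If $M$ is a $\Q$-polarization, we fix a rigidified symmetric line bundle over $K$ whose class is a multiple of $M$. For suitably divisible $D$ we denote by $M^D$ its power with class $DM$.

\begin{proposition}\label{prop:zero}
There are a nonzero quotient $q:A\to A'$, a $\Q$-polarization $M$ on $A'$ defining the quotient norms, and a real number $\tau\geq\frac12\mu(A)R^{c/n}$, such that the following hold with $\varepsilon=\tau/(6n^2)$:
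\begin{enumerate}
\item[(a)] every nonzero section $\sigma$ of $M^D$ has $\nu_0(\sigma)\leq\tau D$;
\item[(b)] for infinitely many $D$, the terms of weight at most $\varepsilon D$ in the expansion at $0$ of a section of $M^D$ on $A'_\CC$ can be prescribed arbitrarily.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\tau(L)$ be the supremum of $\nu_0(Z)/D$ over the effective divisors $Z$ on $A_\CC$ that are numerically equivalent to $DL$ for some $D>0$. It is finite, because $\nu_0$ is at most $R$ times the multiplicity. The number of monomials of weight at most $uD$ is asymptotic to $(uD)^n/(n!R^c)$. Comparing with $h^0(L^D)=\chi(A)D^n$ we find $\tau(L)\geq\mu(A)R^{c/n}$.

For $t>0$ let $Y_t$ be the intersection of the supports of all such $Z$ with $\nu_0(Z)>tD$. This closed set contains $0$, grows with $t$, and differs from $A$ if $t<\tau(L)$. It is stable under $\operatorname{Aut}(\CC/K)$. We claim that
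\begin{equation}\label{eq:diff}
\nu_0(Z)=uD,\quad u>t,\quad Q\in Y_t\qquad\Longrightarrow\qquad\nu_Q(Z)\geq(u-t)D .
\end{equation}
Write $Z$ as the divisor of a section $\sigma$ of a line bundle $\mathcal{L}$. Let $\mathcal{D}_k$ be the sheaf of differential operators on $\mathcal{L}$ that are locally combinations of the $\partial^\beta$ of weight at most $k$. The filtration by the order shows that $\mathcal{D}_k$ is a successive extension of trivial bundles. Fix a very ample bundle $\mathcal{H}$ with class $D_0L$. Since $H^1(\mathcal{H})=0$, the sheaf $\mathcal{H}\otimes\mathcal{D}_k$ is globally generated. Its sections send $\sigma$ to sections of $\mathcal{H}\otimes\mathcal{L}$ of order at least $uD-k$ at $0$. If $uD-k>t(D+D_0)$ these all vanish at $Q$, so $\nu_Q(\sigma)>k$. Applying this to large powers of $\sigma$ gives \eqref{eq:diff}.

Translation preserves numerical equivalence, so \eqref{eq:diff} implies $Y_t+Y_{t'}\subseteq Y_{t+t'}$. Take $t=\tau(L)/(2n^2)$, and let $B$ be the abelian subvariety generated by the irreducible components of $Y_t$ through $0$. It is defined over $K$ and is a sum of at most $n$ of these components, possibly repeated. Thus $B\subseteq Y_{nt}$, and in particular $B\neq A$.

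Suppose that $B\neq 0$. Let $B^\perp$ be its orthogonal complement, and let $M$ be the $\Q$-polarization on $A/B$ that pulls back to $L$ on $B^\perp$. Take $Z$ with $\nu_0(Z)=uD$ and $u>nt$, and take $b\in B$ such that $Z$ does not contain $b+B^\perp$. The map $b+B^\perp\to A/B$ is \'etale, say of degree $N$. The direct image $Z'$ of the restriction of $Z$ to $b+B^\perp$ has class $NDM$.

By \eqref{eq:diff}, the derivatives of weight less than $(u-nt)D$ of a local equation of $Z$ vanish along $B$. So do their further derivatives in the directions of $\lie_B$. A vector of $\lie_{B^\perp}$ that maps into the image of $W$ is the sum of a vector of $W$ and one of $\lie_B$. Hence each of the $N$ points above $0$ contributes at least $(u-nt)D$ to $\nu_0(Z')$. This proves
\[
\tau(M)\geq\left(1-\frac1{2n}\right)\tau(L).
\]
We replace $(A,L)$ by $(A/B,M)$ and repeat, keeping the same value of $n$. After fewer than $n$ steps we reach a quotient $(A',M)$ for which $\tau:=\tau(M)\geq\tau(L)/2$ and $0$ is an isolated point of $Y_t$, where $t=\tau/(2n^2)$. Property (a) holds by definition.

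For (b), choose finitely many divisors of the same class $D_0M$, with $\nu_0>tD_0$ and intersection $Y_t$. We may take $D_0$ large and divisible. Adding divisors of class $D_0M$ that avoid $0$, we obtain sections of $M^{2D_0}$ with $\nu_0>tD_0$ for which $0$ is an isolated common zero. Let $\mathcal{I}$ be the ideal they generate. The bundle induced by $\mathcal{I}\otimes M^{3D_0}$ on the blow-up of $\mathcal{I}$ is ample, so $H^1(\mathcal{I}^k\otimes M^{3kD_0})=0$ for large $k$ (see \cite[Lemma 5.4.24]{Laz}). Thus $H^0(M^{3kD_0})$ surjects onto $\mathcal{O}_0/\mathcal{I}_0^k$. Every element of $\mathcal{I}_0^k$ has order greater than $ktD_0=\varepsilon\cdot 3kD_0$, and (b) follows.
\end{proof}

\subsection{The determinant}

\begin{proposition}\label{prop:det}
Let $q:A\to A'$ be a nonzero quotient, with a $\Q$-polarization $M$ defining the quotient norms, and suppose that (a) and (b) hold for some positive $\tau$ and $\varepsilon$. Put $\eta=\|q\lambda\|$. For every positive integer $S$ such that $\delta\leq\min(\eta/2,e^{-C_1RS})$ we have
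\[
\frac{\varepsilon S}{8n}\leq C_2\left(\eta^2S^2+dn+d\tau\left(h+\log\frac{2nR}{\eta}\right)\right).
\]
\end{proposition}
\begin{proof}
Since $A_\lambda=A$ we have $0<\eta\leq 1$. Let $D_1$ tend to infinity through the integers in (b), and set $D=2nD_1$. Let $\Gamma_D=q^*H^0(A',M^D)$, let $r$ be its dimension, and let $\sigma_1,\ldots,\sigma_r$ be the basis given by lemma \ref{lemma:metrics}. Notice that $\log r=o(D)$. The leading forms of the elements of $\Gamma_D$ span a graded space $\gr\Gamma_D$ of dimension $r$.

In any adapted coordinates, call a set $I$ of $r$ monomials \emph{admissible} if the corresponding coefficients form a basis of the dual of $\gr\Gamma_D$. By (a), these monomials have weight at most $\tau D$. Let $\Delta_I$ be the determinant of the matrix of the coefficients of the monomials of $I$ in $\sigma_1,\ldots,\sigma_r$. In a basis compatible with the filtration by $\nu_0$ this matrix becomes block triangular, and the diagonal blocks only involve leading forms. So $\Delta_I$ does not depend on the local trivialization, provided that it extends the rigidification. For the same reason it is unchanged by a substitution $z\mapsto z+(\text{terms of degree}>R)$.

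Fix an admissible set in the coordinates $z_i$ dual to the $\partial_i$, and let $\Delta\in K^\times$ be its determinant. We estimate $\Delta$ at every place.

\medskip\noindent\emph{Finite places.} Let $v$ be a place above $p$ of an extension over which the $\partial_i$ are integral. In integral coordinates on the formal group, the coefficient of $z^\beta$ in $\exp(\sum z_i\partial_i)$ becomes integral after multiplication by $\beta!$.

If $p>R$, the truncation of this series in degree $R$ is integral, and we can use it in place of $\exp$. A power series bounded by $1$ on the open unit polydisc has integral coefficients. Hence $|\Delta|_v\leq 1$ by lemma \ref{lemma:metrics}.

If $p\leq R$, the whole series becomes integral after replacing $z$ by $p^{1/(p-1)}z$. Hence $|\Delta|_v\leq|p|_v^{-r\tau D/(p-1)}$. Since $\sum_{p\leq R}\log p/(p-1)=O(\log R)$, the finite places contribute at most
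\begin{equation}\label{eq:finite}
rD\cdot O(d\tau\log R)
\end{equation}
to the logarithmic product formula.

\medskip\noindent\emph{Infinite places.} A section $\sigma\in\Gamma_D$ corresponds to a theta function $\vartheta$ on the complex tangent space, with
\begin{equation}\label{eq:growth}
|\vartheta(z)|\leq\|\sigma\|_{\sup}\exp(\pi D\|qz\|^2/2).
\end{equation}
Cauchy's inequality on the polydisc $|z_i|\leq e^{-h}/n$ gives, at every embedding,
\begin{equation}\label{eq:infinite}
\log|\Delta|\leq rD\left(\tau(h+\log n)+2+o(1)\right).
\end{equation}

\medskip\noindent\emph{The distinguished embedding.} Let $\lambda'$ be the orthogonal projection of $\lambda$ on $W\otimes\CC$. Let $x$ be a linear form of norm $1$ that factors through $q$ and satisfies $x(\lambda)=\eta$. Then $|x(\lambda')|\geq\eta/2$ and $\|q\lambda'\|\leq2\eta$.

Take the basis $e_1,\ldots,e_n$ consisting of $e_1=\lambda'$, an orthonormal basis of $(W\otimes\CC)\cap\ker x$, and an orthonormal basis of $(W\otimes\CC)^\perp$. The dual coordinates $y_1,\ldots,y_n$ are adapted, and $|y_i(\partial_j)|\leq3e^h/\eta$. By the Cauchy--Binet formula, applied in each weight, there is an admissible set $I$ of monomials in $y$ such that
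\begin{equation}\label{eq:binet}
\log|\Delta|\leq\log|\Delta_I|+rD\left(\tau\log(3ne^h/\eta)+o(1)\right).
\end{equation}

We first show that many monomials of $I$ have a large exponent of $y_1$. The form $x$ has weight $1$, and its restriction to $W\otimes\CC$ is a nonzero multiple of $y_1$. By (b) there is $\sigma_0\in\Gamma_{D_1}\otimes\CC$ with leading form $y_1^{j_0}$, where $j_0=\lfloor\varepsilon D_1\rfloor$. The space $\sigma_0\Gamma_{D-D_1}$ has dimension at least $(1-\frac1{2n})^nr\geq r/2$, and all its leading forms are divisible by $y_1^{j_0}$. As $I$ is admissible, it follows that
\begin{equation}\label{eq:half}
\text{at least $r/2$ monomials of $I$ are divisible by $y_1^{j_0}$.}
\end{equation}

Next we bound individual coefficients. Let $\sigma\in\Gamma_D\otimes\CC$ have sup norm at most $1$ and $\nu_0(\sigma)\geq m$, and let $\vartheta$ be its theta function. Let $y_1^jy^\beta$ be a monomial of weight $m$, where $y^\beta$ does not involve $y_1$. We claim that its coefficient $a$ in $\vartheta$ satisfies
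\begin{equation}\label{eq:coeff}
\log|a|\leq D\cdot O(\eta^2S^2+n)-jS/2 .
\end{equation}
Let $f(y_1)$ be the coefficient of $y^\beta$ in $\vartheta(\sum y_ie_i)$, so that $|a|\leq|f|_1$. By \eqref{eq:growth} and Cauchy's inequality, $|f|_{12S}\leq G$ for a number $G$ with $\log G=D\cdot O(\eta^2S^2+n)$. This settles the case $j=0$.

For $j\geq1$ put $T=\lceil j/2\rceil$, and write $\lambda'=\lambda+\delta w$ with $w\in(W\otimes\CC)^\perp$ and $\|w\|\leq1$. For integers $1\leq k\leq S$ and $0\leq i<T$, let $\psi(\zeta)$ be the coefficient of $y_1^iy^\beta$ in
\[
\vartheta\Big(k\lambda+\zeta w+\sum_\ell y_\ell e_\ell\Big).
\]
For a suitable implied constant we also have $|\psi|_1\leq G$. Because $k\lambda$ is a period, $\vartheta$ has weighted order at least $m$ at $k\lambda$. So $\psi$ vanishes at $0$ to order at least $(j-i)/R\geq T/R$. Schwarz's lemma gives
\[
|f^{(i)}(k)|/i!=|\psi(k\delta)|\leq G\,(S\delta)^{T/R}\leq G\,e^{-(C_1-1)ST}.
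\]
If $C_1$ is large enough, lemma \ref{lemma:hermite} yields $|f|_1\leq3G\cdot3^{-ST}$, which proves \eqref{eq:coeff}.

Choose a Hermitian norm on $\Gamma_D\otimes\CC$ between the sup norm and $r$ times the sup norm, and an orthonormal basis compatible with the filtration by $\nu_0$. The determinant of the $\sigma_i$ in this basis is at most $e^{o(rD)}$ in absolute value. Applying \eqref{eq:coeff} to the diagonal blocks and using \eqref{eq:half}, we get
\begin{equation}\label{eq:gain}
\log|\Delta_I|\leq rD\left(O(\eta^2S^2+n)-\frac{\varepsilon S}{8n}+o(1)\right).
\end{equation}
We now write the product formula for $\Delta$, using \eqref{eq:binet} and \eqref{eq:gain} at the distinguished embedding and \eqref{eq:finite} and \eqref{eq:infinite} elsewhere. Dividing by $rD$ and letting $D\to\infty$ gives the result.
\end{proof}

\subsection{Proof of theorem \ref{thm:forms} and two consequences}

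\begin{proof}[Proof of theorem \ref{thm:forms}]
Take $q,M,\tau,\varepsilon$ as in proposition \ref{prop:zero}. It suffices to show that $\tau\leq\Xi^{O(1)}$, so we can assume $\tau\geq1$. Set $\eta=\|q\lambda\|$ and $h'=h+\log(2nR/\eta)$.

We apply proposition \ref{prop:det} twice, with $\varepsilon/\rho$ in place of $\varepsilon$, where $\rho$ is either $R$ or $1$. In both cases we take $S=\lceil192\,C_2\rho dn^4h'\rceil$, where we may suppose $C_2\geq 1$. The last two terms on the right of the inequality then add up to at most half of the left hand side. So whenever the proposition applies it gives
\begin{equation}\label{eq:tau}
\tau=O(\rho n^3\eta^2S)=O(\rho^2dn^7h'\eta^2).
\end{equation}

First replace $W$ by $\lie_A$, so that the distance is zero and $\nu_0$ is the usual multiplicity. Property (a) remains true, and (b) holds with $\varepsilon/R$. Thus \eqref{eq:tau} holds with $\rho=R$. Since $\tau\geq1$, it implies $\log(1/\eta)=O(\log(2dnRh))$, whence $h'=O(\Xi)$.

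Now return to $W$ and take $\rho=1$. We have $S\leq\Xi^{O(1)}$ and $\log(2/\eta)=O(\Xi)$. For $C_0$ large enough, the hypothesis on $\delta$ therefore allows us to apply the proposition, and \eqref{eq:tau} gives $\tau\leq\Xi^{O(1)}$.
\end{proof}

\begin{corollary}\label{cor:forms}
Suppose that $c\geq1$ and that $\mu(A)\geq1/\ell$, where $\ell\geq1$. Then
\[
\log\dist(\lambda,W\otimes\CC)\geq-(2dnh\ell)^{O(n/c)}.
\]
\end{corollary}
\begin{proof}
Let $U=2dnh\ell$ and $R=\lceil U^{an/c}\rceil$ with $a\geq 1$. Then $\Xi\leq3aU^3$ and $\mu(A)R^{c/n}\geq U^{a-1}$. If $a$ is a large absolute constant the conclusion of theorem \ref{thm:forms} fails, so $\delta>\exp(-R\,\Xi^{C_0})$.
\end{proof}

The case $c=0$ gives the form of the period theorem that we shall need.

\begin{corollary}\label{cor:period}
Let $A$ be a polarized abelian variety of dimension $n$ that has an $h$-basis. Let $\lambda$ be any nonzero period with $\|\lambda\|\leq e^h$. Then $\mu(A_\lambda)\leq(2dnh)^{O(1)}\|\lambda\|^2$.
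\end{corollary}
\begin{proof}
Choose $u\in\Q$ with $1/2\leq u\|\lambda\|^2\leq1$, and put $Y=u\,\mu(A_\lambda)$. We have to bound $Y$, and can assume $Y\geq1$. We have $u\leq Y$ and $\log\chi(A_\lambda)\leq n(\log Y+2h+1)$. By \eqref{eq:proj}, after multiplying the polarization by $u$ the variety $A_\lambda$ has an $h''$-basis with $h''=4n(h+\log Y)$. Theorem \ref{thm:forms} with $c=0$ and $R=2$ gives $Y\leq(2dn(h''+1))^{C_0}$, hence $Y\leq(2dnh)^{O(1)}$.
\end{proof}

\section{The size of the periods and of the endomorphisms}\label{sect:size}

We return to the curve $X$ and equip $J$ with its principal polarization. Write $V=H_1(X(\CC),\Q)$ and $E=\End^0(J)$. Let $\partial_1,\ldots,\partial_g$ be the basis of $\lie_J$ dual to the $\omega_i$.

We call a quantity \emph{moderate} if its absolute value is at most $\exp(s^{O(1)})$. A matrix over $K$ has \emph{moderate height} if the coordinates of its entries in the basis $1,\theta,\ldots,\theta^{d-1}$ have moderate numerators and denominators. We freely use Cramer's rule and Liouville's inequality in the following form. Given a linear system of moderate height, with $s^{O(1)}$ equations and unknowns, its kernel has a basis of moderate height. Moreover, the distance from a complex vector to the complex kernel is at most a moderate multiple of the error with which that vector satisfies the system.

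\subsection{Computing the period matrix}

\begin{lemma}\label{lemma:periods}
A basis of $H_1(X(\CC),\Z)$ and its intersection matrix can be computed in time $s^{O(1)}$. The corresponding period matrix $\Pi\in\operatorname{M}_{g,2g}(\CC)$ is moderate, and can be computed to within $2^{-N}$ in time $(s+N)^{O(1)}$.
\end{lemma}
\begin{proof}
We check the cost of the classical method \cite{TT,BSZ}. Let $\Sigma$ be the set of roots of $\operatorname{disc}_yF$. Its elements are moderate. For some integer $0\leq j\leq|\Sigma|^2$ the numbers $\operatorname{Re}b+j\operatorname{Im}b$, for $b\in\Sigma$, are distinct, and by Liouville's inequality their differences have moderate inverses. We can therefore draw a parallelogram of moderate size, cut by parallel segments into cells containing one point of $\Sigma$ each, such that $1/\dist(x,\Sigma)$ is moderate on all the edges.

Along an edge,
\[
\int\frac{|dx|}{\dist(x,\Sigma)}\leq\sum_{b\in\Sigma}\int\frac{|dx|}{|x-b|}\leq s^{O(1)}.
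\]
So the edges are covered by $s^{O(1)}$ discs, with centres on the edges and radii about a quarter of the distance from the centre to $\Sigma$. On the discs of twice the radius the branches $y(x)$ are moderate. So are the inverses of their differences and the function $1/F_y$, because the inverse of the discriminant is. Thus $s^{O(1)}+N$ terms of the Taylor expansions suffice to match the branches and to integrate the $\omega_i$. These terms are obtained in polynomial time by root finding at the centres and Newton iteration.

Each face of our graph in $\mathbb{P}^1(\CC)$, including the outer one, contains at most one branch point. Its inverse image is therefore the $1$-skeleton of a cell decomposition of $X(\CC)$. The homology and the intersection form are then found by integer linear algebra in polynomial time.
\end{proof}

\subsection{Bounding the endomorphisms}

\begin{lemma}\label{lemma:neron}
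\begin{enumerate}
\item There is a moderate positive integer $N_0$ such that the vectors $N_0\partial_i$ are integral.
\item At every complex embedding, the Gram matrix of the $\partial_i$ and its inverse are moderate. The same holds for the chosen basis of $H_1(X(\CC),\Z)$.
\item If an endomorphism of $J$ has a moderate matrix on homology, its matrix on $\lie_J$ has moderate height.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Choose an integer $x_0\notin\Sigma$ with $0\leq x_0\leq|\Sigma|$ and a root $y_0$ of $F(x_0,y)$. Put $K'=K(y_0)$ and $w=F_y(x_0,y_0)$. The polynomial
\[
G(t,u)=w^{-2}F(x_0+w^2t,\ y_0+wu)
\]
has coefficients in $\mathcal{O}_{K'}$ and satisfies $G(0,0)=0$, $G_u(0,0)=1$. The scheme $\{G=0,\ G_u\neq0\}$ is smooth over $\mathcal{O}_{K'}$. Hence the Abel--Jacobi map based at $(x_0,y_0)$ extends to a map from this scheme to the N\'eron model $\mathcal{J}$ of $J_{K'}$. So every invariant differential $\sum a_i\omega_i$ of $\mathcal{J}$ has an integral expansion in $t$.

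The first $2g-1$ coefficients in the expansions of the forms $\omega_i=wP_i\,dt/G_u$ are algebraic integers with moderate conjugates. They form a matrix of rank $g$, since a nonzero regular differential has $2g-2$ zeros. Let $N_0$ be the absolute value of the norm of a nonzero maximal minor. Then the $N_0a_i$ are integral, so $N_0\partial_i\in\operatorname{Lie}\mathcal{J}$.

(2) The norm on the tangent space is dual to the $L^2$ norm on differentials. Cauchy's inequality on a disc around $x_0$ bounds the first $2g-1$ coefficients of a differential by a moderate multiple of its $L^2$ norm. Inverting the same minor shows that the $\|\partial_i\|$ are moderate. The $\|\omega_i\|$ are moderate by the Riemann bilinear relations and lemma \ref{lemma:periods}, applied to each embedding. Finally, the Gram matrix of the homology basis is moderate and has determinant $1$.

(3) The Arakelov degree of $\operatorname{Lie}\mathcal{J}$ is at most $O(g[K':\Q])$, by Bost's lower bound $h_F(J)\geq-O(g)$ for the stable Faltings height (see the appendix of \cite{GR}). By (2), the sublattice spanned by the $N_0\partial_i$ has degree at least $-s^{O(1)}$. Its index is therefore moderate, and is a denominator for the tangent matrix of any endomorphism $a$. The square of the operator norm of $a$ is the largest eigenvalue of $a^\dagger a$, where $\dagger$ is the Rosati involution. It is thus the same at all embeddings, and we conclude by (2).
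\end{proof}

\begin{proposition}\label{prop:small}
The algebra $E$ is spanned by endomorphisms whose matrices on homology are moderate. Its central idempotents have moderate height.
\end{proposition}
\begin{proof}
Let $\lambda$ be the period of $J^{2g}$ given by the homology basis. By lemma \ref{lemma:neron} and corollary \ref{cor:period}, $\chi(A_\lambda)$ is moderate. By lemma \ref{lemma:minimal} this is the covolume of the lattice $\End_E(V)\cap\operatorname{M}_{2g}(\Z)$, which therefore has a moderate basis. The first claim follows because $E$ is the commutant of $\End_E(V)$. The second follows because the central idempotents of a semisimple $\Q$-algebra can be computed from a basis in polynomial time \cite{FR}.
\end{proof}

\subsection{Subvarieties with balanced period lattices}

The bound in corollary \ref{cor:forms} is polynomial in $\ell$ rather than in $\log\ell$, so we need periods that are short compared with the covolume.

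\begin{lemma}\label{lemma:balanced}
Every isotypic component of $J$ contains a nonzero abelian subvariety $B$ such that $\chi(B)$ is moderate and the ratio of the last to the first successive minimum of $\Lambda_B$ is at most $s^{O(1)}$. The projector $e_B$ has moderate height.
\end{lemma}
\begin{proof}
Choose $B$ for which $\mu=\mu(B)$ is minimal among the nonzero subvarieties of the component. The component has moderate $\chi$ by proposition \ref{prop:small}, so $\chi(B)$ is moderate. The endomorphism $\chi(B)e_B$ has norm $\chi(B)$, which gives the last claim. Let $\lambda$ be a shortest nonzero period of $B$. By \eqref{eq:proj} and corollary \ref{cor:period},
\[
\mu\leq\mu(A_\lambda)\leq s^{O(1)}\|\lambda\|^2 .
\]

Let $\widehat B$ be the dual variety, with the $\Q$-polarization that makes the tangent map of the polarization $B\to\widehat B$ an isometry. Its period lattice is isometric to the dual of $\Lambda_B$. If $Y\subseteq\widehat B$ is a nonzero subvariety and $Y'\subseteq B$ is its annihilator, then
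\[
\chi(Y)=\chi(Y')/\chi(B)\geq\mu^{-\dim Y}.
\]
Multiplying by $\chi(B)$ we get a polarization on $\widehat B$, for which the image of an integral basis of $\lie_B$ provides an $s^{O(1)}$-basis. Corollary \ref{cor:period} now shows that a shortest nonzero period $\widehat\lambda$ of $\widehat B$ satisfies $\mu^{-1}\leq s^{O(1)}\|\widehat\lambda\|^2$. By the transference theorem \cite{Ban}, the last minimum of $\Lambda_B$ is at most $2g/\|\widehat\lambda\|\leq s^{O(1)}\mu^{1/2}$.
\end{proof}

\section{Determining the endomorphisms}\label{sect:algo}

\subsection{The algebra of numerical endomorphisms}

Let $M\mapsto M^\dagger$ be the adjoint for the intersection form. Consider the algebra
\[
\mathcal{R}=\operatorname{M}_{2g}(\Q)\times\operatorname{M}_g(K)\times\operatorname{M}_g(K)^{\mathrm{op}},\qquad(M,\alpha,\alpha')^\dagger=(M^\dagger,\alpha',\alpha).
\]
The triples with entries in $\Z$ and $\Z[\theta]$ form an order $\mathcal{R}_\Z$, which we identify with $\Z^r$ by means of the powers of $\theta$. The \emph{defect} of a triple is
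\[
\operatorname{def}(M,\alpha,\alpha')=(\alpha\Pi-\Pi M,\ \alpha'\Pi-\Pi M^\dagger).
\]
An element $a\in E$ gives a triple of defect zero: its matrix on homology, followed by the tangent matrices of $a$ and $a^\dagger$. By proposition \ref{prop:small} and lemma \ref{lemma:neron}, the image of $E$ is spanned by vectors of $\mathcal{R}_\Z$ of length at most $H=2^{s^{C_3}}$. The integer constant $C_4$ below is taken sufficiently large.

\begin{algorithm}\label{algo:num}
The input is $X$ and an integer $\kappa\geq4$. Set $N=s^{C_4\kappa}$.
\begin{enumerate}
\item Compute a rational matrix $\Phi$ within distance $1$, in operator norm, of the real linear map $2^N\operatorname{def}$.
\item Compute an LLL-reduced basis $b_1,\ldots,b_r$ of $\mathcal{R}_\Z$ for the quadratic form $|v|^2+|\Phi v|^2$. Let $j$ be the last index whose Gram--Schmidt vector has length at most $2H$.
\item Return the $\Q$-subalgebra $\Num$ of $\mathcal{R}$ generated by $b_1,\ldots,b_j$ and $b_1^\dagger,\ldots,b_j^\dagger$.
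\end{enumerate}
\end{algorithm}

By lemma \ref{lemma:periods} and \cite{LLL} this takes time $s^{O(\kappa)}$. We call a quantity \emph{negligible} if it is at most $2^{-N}\exp(s^{O(1)})$, with an exponent independent of $\kappa$ and $C_4$.

\begin{proposition}\label{prop:num}
The algebra $\Num$ contains $E$ and has a basis of moderate vectors of $\mathcal{R}_\Z$ with negligible defect. It acts faithfully on $V$ and is semisimple. The $\Num\otimes\R$-modules $V\otimes\R$ and $\lie_J\otimes_K\CC$, defined by the first and second components, are isomorphic.
\end{proposition}
\begin{proof}
Every lattice vector of length at most $2H$ for the quadratic form lies in the span of $b_1,\ldots,b_j$. Hence $E\subseteq\Num$. By \cite{LLL} the vectors $b_1,\ldots,b_j$ have length at most $2^{r+1}H$, so they are moderate and have negligible defect. The same holds for the words of length at most $r$ in the generators, and these span $\Num$.

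If the action on $V$ were not faithful, $\Num$ would contain a nonzero moderate vector $(0,\alpha,\alpha')\in\mathcal{R}_\Z$ with negligible defect. The real isomorphism $\Pi:V\otimes\R\to\lie_J\otimes\CC$ has moderate inverse. So $\alpha$ and $\alpha'$ would be negligible, contradicting Liouville's inequality. We now identify $\Num$ with its image in $\End(V)$.

Let $I$ be the complex structure on $V\otimes\R$. By Cramer's rule, $\|MI-IM\|/\|M\|$ is negligible for every nonzero $M\in\Num$. The Euclidean adjoint of $M$ is $I^{-1}M^\dagger I$, and it differs from $M^\dagger$ by a negligible multiple of $\|M\|$. Hence $\operatorname{tr}(MM^\dagger)>0$. As $M^\dagger\in\Num$, the element $M$ cannot lie in the radical, so $\Num$ is semisimple.

For an element $(M,\alpha,\alpha')$ of our basis, $\operatorname{tr}M-2\operatorname{Re}\operatorname{tr}\alpha$ is negligible. It is also an algebraic integer of degree at most $d^2$ with moderate conjugates, so it is zero. The two modules have the same character and are therefore isomorphic.
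\end{proof}

\subsection{Comparing the commutants}

For an algebra $\mathcal{S}$ acting on a $\Q$-vector space, let $\com(\mathcal{S})$ be the dimension of its commutant. Choose a subvariety $B_i$ as in lemma \ref{lemma:balanced} in the isotypic component of each $J_i$, and put $e_i=e_{B_i}$.

\begin{proposition}\label{prop:com}
Let $e$ be one of the $e_i$, or the sum of two distinct ones. For the actions on $eV$ we have
\[
\com(e\Num e)>(1-1/\kappa)\com(eEe).
\]
\end{proposition}
\begin{proof}
Let $B$ be the corresponding variety $B_i\subseteq J$ or $B_i\times B_j\subseteq J^2$. Its rational homology, tangent space and endomorphism algebra are $eV$, $e\lie_J$ and $eEe$. We rescale the polarization of each factor by a rational number of moderate height. By lemma \ref{lemma:balanced} we can do so in such a way that all nonzero periods of $B$ have norm at least $s^{-O(1)}$, while $eV$ has a basis of periods $\gamma_1,\ldots,\gamma_m$ with $\sum\|\gamma_k\|^2\leq1$.

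Let $\lambda=(\gamma_1,\ldots,\gamma_m)$ and $A=A_\lambda\subseteq B^m$. Then $\|\lambda\|\leq1$, and $\mu(A)\geq s^{-O(1)}$ by Minkowski's theorem. By lemma \ref{lemma:minimal} we have
\[
\lie_A=\Hom_{eEe}(eV,e\lie_J),\qquad n:=\dim A=\tfrac12\com(eEe).
\]
Consider the $K$-subspace
\[
W=\Hom_{e\Num e}(eV,e\lie_J)\subseteq\lie_A .
\]
The last statement of proposition \ref{prop:num} shows that $\dim_KW=\frac12\com(e\Num e)$.

In the coordinates of the ambient power of $J$, the spaces $W$, $\lie_A$ and $\Lambda_A\otimes\Q$ are defined by linear systems of moderate height. In particular $\chi(A)$ is moderate for the original polarization. By lemma \ref{lemma:neron} and \eqref{eq:proj}, $W$ is spanned by part of an $s^{O(1)}$-basis of $\lie_A$.

As a linear map on $eV$, the period $\lambda$ is the restriction of $\Pi$. It satisfies the equations $\alpha\phi=\phi M$ that define $W$ with negligible error, so $\dist(\lambda,W\otimes\CC)$ is negligible. If the codimension of $W$ were at least $n/\kappa$, corollary \ref{cor:forms} would give $N\leq s^{O(\kappa)}$. This is false for $C_4$ large enough.
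\end{proof}

We need one more lemma, of a purely algebraic nature.

\begin{lemma}\label{lemma:dominant}
Let $\mathcal{S}\subseteq\mathcal{T}$ be subalgebras of $\End(U)$ containing the identity, where $U$ is a finite-dimensional $\Q$-vector space. Suppose that $\mathcal{S}$ is simple, that $\mathcal{T}$ is semisimple, and that $\com(\mathcal{T})>(1-1/\kappa)\com(\mathcal{S})$ with $\kappa\geq2$. Then $\mathcal{T}$ has a primitive central idempotent $f$ such that $\dim fU>(1-1/\kappa)\dim U$ and $f\mathcal{T}=f\mathcal{S}$.
\end{lemma}
\begin{proof}
Let $\mathcal{T}'\subseteq\mathcal{S}'$ be the commutants. A primitive central idempotent $f$ of $\mathcal{T}$ lies in the simple algebra $\mathcal{S}'$. Putting $\rho_f=\dim fU/\dim U$, we have $\dim f\mathcal{S}'f=\rho_f^2\dim\mathcal{S}'$. The algebra $f\mathcal{T}'$ is a simple subalgebra of $f\mathcal{S}'f$ with the same unit, so the ratio $m_f=\dim f\mathcal{S}'f/\dim f\mathcal{T}'$ is an integer. Since $\sum\rho_f=1$,
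\[
1-\frac1\kappa<\sum_f\frac{\rho_f^2}{m_f}\leq\max_f\frac{\rho_f}{m_f}.
\]
For an $f$ attaining the maximum we must have $m_f=1$ and $\rho_f>1-1/\kappa$. Thus $f\mathcal{T}$ and $f\mathcal{S}$ have the same commutant in $\End(fU)$, and they are equal.
\end{proof}

\subsection{Proof of the main theorems}

Let $z_i$ be the central idempotent of $E$ corresponding to $J_i$, and let $E_i=z_iE$.

\begin{proposition}\label{prop:blocks}
There are distinct primitive central idempotents $f_1,\ldots,f_l$ of $\Num$ such that
\[
z_i(f_i\Num)z_i=f_iE_i\cong E_i\qquad\text{and}\qquad\rho_i:=\frac{\dim f_iz_iV}{\dim z_iV}>1-\frac1\kappa .
\]
\end{proposition}
\begin{proof}
For an idempotent $e\in\Num$, the primitive central idempotents of $e\Num e$ are the nonzero elements $fe$, where $f$ runs over those of $\Num$. Proposition \ref{prop:com} and lemma \ref{lemma:dominant} thus give $f_i$ with $e_if_i\Num e_i=f_ie_iEe_i$ and $\dim f_ie_iV>(1-1/\kappa)\dim e_iV$. The idempotent $e_i$ cuts out the same proportion of every $E_i$-module, so $\dim f_ie_iV=\rho_i\dim e_iV$. Since $z_i\in E_ie_iE_i$, we also get
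\[
z_if_i\Num z_i\subseteq E_i(e_if_i\Num e_i)E_i=f_iE_i ,
\]
and the opposite inclusion is clear.

It remains to see that the $f_i$ are distinct. Put $c_f=\dim\End_{\Num}(fV)$ and $c_i=\com(e_iEe_i)$. By Morita equivalence,
\[
\com(e\Num e)=\sum_{fe\neq0}c_f\qquad\text{and}\qquad c_{f_i}=\rho_i^2c_i>\tfrac9{16}c_i .
\]
Suppose that $f_i=f_j$ with $i\neq j$, and let $e=e_i+e_j$. Then
\[
\com(e\Num e)\leq c_i+c_j-c_{f_i}<\tfrac{23}{32}(c_i+c_j)<\tfrac34\com(eEe).
\]
This contradicts proposition \ref{prop:com}, since $\kappa\geq4$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:algebra}]
Run algorithm \ref{algo:num} with $\kappa=4$ and compute the simple factors $f\Num$ of $\Num$, which takes polynomial time \cite{FR}. List them in decreasing order of $\dim fV$. By proposition \ref{prop:blocks}, $f_i\Num$ is Morita equivalent to $E_i$, so it is a matrix algebra over $\End^0(J_i)$. This is (2). In the situation of (1) we have $z_1=1$, hence $f_1\Num\cong E$ and $\dim f_1V>\frac34\dim V$. So $f_1\Num$ is the first algebra in the list.
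\end{proof}

For a primitive central idempotent $f$ of $\Num$, let $k_f$ be the degree of the simple algebra $\End_{\Num}(fV)$, that is, the square root of its dimension over its centre. It is computed by linear algebra.

\begin{algorithm}\label{algo:ring}
The input is $X$. For $\kappa=4,8,16,\ldots$ do the following.
\begin{enumerate}
\item Compute $\Num$ by algorithm \ref{algo:num}, together with the integers $k_f$.
\item If $k_f<\kappa$ for every $f$, return $\Num\cap\operatorname{M}_{2g}(\Z)$, with its action on $\lie_J$, and stop.
\end{enumerate}
\end{algorithm}

\begin{proof}[Proof of theorem \ref{thm:ring}]
Let $k_i$ be the degree of $\End_E(z_iV)$. It equals $2\dim J_i$ divided by the degree over $\Q$ of a maximal subfield of $\End^0(J_i)$, so $k(J)=\max k_i$. By proposition \ref{prop:blocks} we have $\End_{\Num}(f_iV)\cong f_i\End_E(z_iV)f_i$, whence
\[
(1-1/\kappa)k_i<k_{f_i}=\rho_ik_i\leq k_i .
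\]

Suppose that $k(J)<\kappa$. As $k_{f_i}$ and $k_i$ are integers, they are equal, so $\rho_i=1$ and $z_iV\subseteq f_iV$. The $f_i$ are distinct and the $z_i$ add up to $1$, so $f_i=z_i$ for all $i$. Therefore $\Num=E$, and the algorithm stops with the correct answer.

Conversely, if the algorithm stops at $\kappa$, then $(1-1/\kappa)k_i<\kappa-1$ for all $i$, so $k(J)<\kappa$. The output is thus always correct. It is produced for some $\kappa\leq\max(4,2k(J))$, which gives the running time.
\end{proof}

\begin{remark}
Both theorems apply over any finite extension of $K$ given as part of the input. They yield the geometric endomorphisms whenever a field of definition for these is supplied. For semistable Jacobians over $\Q$ no extension is needed, by a theorem of Ribet \cite{Rib}. We do not address the problem of finding such a field in general.
\end{remark}

\begin{remark}\label{rmk:limits}
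We expect that $\Num=E$ already at polynomial precision. What we cannot exclude is that $\Num$ has spurious simple factors acting on a small proportion of the homology of a simple factor of $J$. These correspond to subspaces $W$ with $n/c$ large, for which corollary \ref{cor:forms} is no longer polynomial. This is why theorem \ref{thm:algebra}(1) takes the hypothesis on $J$ as a promise, and why it gives the algebra but not its action on homology.
\end{remark}

\end{document}
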